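\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Symmetric Sets with Minimal Gaussian\\ Surface Area in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^{n+1}$ have least Gaussian surface area among sets with $\Omega=-\Omega$ and Gaussian volume $c\geq1/2$. It is conjectured that $\Omega$ is a round cylinder. This is known for $n\leq1$ and for $c$ close to $1$.

Taking Viana's isoperimetric theorem for real projective spaces as given, we find the minimum for every $n$ and every $c$. It is attained by a cylinder $B^{k}\times\R^{n+1-k}$, with $k$ depending on $c$ as Morgan predicted. The minimizer is unique up to rotation, except possibly at the $n$ volumes where $k$ changes. At volume $1/2$ the only minimizers are the centered ball and its complement.

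Viana's theorem only yields a dimension-free bound, which is not sharp near $c=1/2$ in any fixed dimension. Our main step does not use it. We show that if the ball is optimal at one volume $c_{0}>1/2$, then it is the unique minimizer at every volume between $1/2$ and $c_{0}$. The tools are a sharp tail inequality for convex critical sets and a min-max theorem for symmetric sweepouts of Gaussian space.
\end{abstract}

\maketitle

\section{Introduction}

Half spaces have the least Gaussian surface area among sets of given Gaussian volume \cite{ST,Bor}. In 2001 Barthe \cite{Bar} asked what happens under a symmetry constraint, and the question reappeared in theoretical computer science \cite{CR,OD}. We write $\gamma$ for both the density $(2\pi)^{-(n+1)/2}e^{-\norm{x}^{2}/2}$ on $\R^{n+1}$ and the measure it defines. The Gaussian surface area of $\Omega\subset\R^{n+1}$ is
$$P(\Omega):=\int_{\partial^{*}\Omega}\gamma(x)\,dx,$$
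where $\partial^{*}\Omega$ is the reduced boundary. We call $\Omega$ \textbf{symmetric} if $\Omega=-\Omega$, and we identify sets that differ by a null set.

\begin{prob}\label{prob}
Given $0<c<1$, minimize $P(\Omega)$ over symmetric $\Omega\subset\R^{n+1}$ with $\gamma(\Omega)=c$.
\end{prob}

Let $I_{n+1}(c)$ be the minimum. Taking complements gives $I_{n+1}(c)=I_{n+1}(1-c)$, so it is enough to treat $c\geq1/2$. Let $B^{k}\subset\R^{k}$ denote a ball centered at the origin, and let $J_{k}(c)$ be the Gaussian surface area of the cylinder $B^{k}\times\R^{n+1-k}$ of Gaussian volume $c$. This number does not depend on $n$.

\begin{conj}[\cite{Hei}, after \cite{Bar,CR,OD}]\label{conj}
Up to rotation, every minimizer of Problem \ref{prob} is a cylinder $B^{k}\times\R^{n+1-k}$ or the complement of one.
\end{conj}

A refinement due to Morgan, recorded in \cite{Hei}, predicts that the best $k$ runs through $1,2,3,\ldots$ as $c$ decreases from $1$ to $1/2$, and that $\inf_{n}I_{n+1}(1/2)=1/\sqrt{\pi}$.

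Heilman \cite{Hei} proved Conjecture \ref{conj} for convex minimizers under conditions on their average curvature. He later showed that a minimizer of the form $\Omega\times\R$ is convex or has convex complement \cite{Hei2}. La Manna \cite{LM} showed that balls of radius less than $\sqrt{n+2}$ are local minimizers. Barchiesi and Julin \cite{BJ} proved that slabs are optimal for $c$ close to $1$. Barchiesi, Cagnetti and Julin \cite{BCJ} developed a rearrangement for unconditional sets, and Milman \cite{Mil} used it to settle the planar case $n=1$.

\subsection{Our contribution}

We first determine which cylinder is best.

\begin{theorem}[\textbf{Ordering of the Cylinders}]\label{thm:order}
There are numbers $1=a_{0}>a_{1}>a_{2}>\cdots$ with limit $1/2$ such that, for $k\geq1$ and $1/2\leq c<1$, the difference $J_{k+1}(c)-J_{k}(c)$ has the sign of $c-a_{k}$.
\end{theorem}

\begin{theorem}[\textbf{Main Result}]\label{thm:main}
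Let $n\geq2$ and $1/2\leq c<1$. If $c<a_{n}$, put $k=n+1$. Otherwise define $k\leq n$ by $a_{k}\leq c<a_{k-1}$. Then
$$I_{n+1}(c)=J_{k}(c).$$
If $c\notin\{a_{1},\ldots,a_{n}\}$, then every minimizer of Problem \ref{prob} is a rotation of $B^{k}\times\R^{n+1-k}$ or, when $c=1/2$, the complement of $B^{n+1}$. Also, $I_{n+1}(1/2)$ decreases to $1/\sqrt{\pi}$ as $n\to\infty$.
\end{theorem}

The proof starts from the following theorem of Viana.

\begin{theorem}[{\cite[Corollary 1.3]{Via}}]\label{thm:viana}
Among antipodally symmetric subsets of the round sphere $S^{M}$ with given volume, the least perimeter is attained by a set $\{x_{1}^{2}+\cdots+x_{k}^{2}\leq\rho^{2}\}$ with $1\leq k\leq M$.
\end{theorem}

Letting $M\to\infty$, as in the classical proof of the Gaussian isoperimetric inequality, gives
\begin{equation}\label{DF}
I_{n+1}(c)\geq\inf_{k\geq1}J_{k}(c),\qquad\forall\,n\geq0,\quad\forall\,1/2<c<1.
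\end{equation}
The infimum includes cylinders with $k>n+1$, which do not fit in $\R^{n+1}$. So \eqref{DF} is not sharp near $c=1/2$, the volume of interest in \cite{CR,OD}. The next theorem closes this gap in every dimension.

\begin{theorem}[\textbf{Optimality of the Ball Propagates}]\label{thm:prop}
Let $n\geq2$. Suppose the centered ball minimizes Problem \ref{prob} for some volume $c_{0}>1/2$. Then for $1/2<c<c_{0}$ the centered ball is the only minimizer. For $c=1/2$ the only minimizers are the centered ball and its complement.
\end{theorem}

\begin{remark}[\textbf{What Is Not Proven Here}]\label{rk}
We quote Theorem \ref{thm:viana} from the literature and do not reprove it. We could not verify one step of its proof in the arXiv version of \cite{Via}. In Section 4 there, a critical point $(\varphi_{0},a_{0},\beta_{0})$ of an auxiliary function is said to give a test function of mean zero, and the argument does not appear to cover $\beta_{0}=0$. We use Theorem \ref{thm:viana} only to obtain \eqref{DF}. A reader who does not wish to rely on it should read Theorem \ref{thm:main} as the statement that the dimension-free bound \eqref{DF} determines the minimizers in each dimension. Theorems \ref{thm:order}, \ref{thm:prop}, \ref{thm:convex} and \ref{thm:width} are unconditional.

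At the volumes $a_{1},\ldots,a_{n}$, two different cylinders are minimizers. We do not show that they are the only ones.
\end{remark}

\subsection{Organization}

\begin{itemize}
\item Section \ref{sec:pre} collects facts about cylinders and local minimizers.
\item Section \ref{sec:convex} proves convexity and the tail inequality (Theorem \ref{thm:convex}).
\item Section \ref{sec:width} proves the min-max theorem (Theorem \ref{thm:width}).
\item Theorems \ref{thm:prop}, \ref{thm:order} and \ref{thm:main} are proven in Sections \ref{sec:prop}, \ref{sec:order} and \ref{sec:main}, respectively.
\end{itemize}

\subsection{Discussion}

Unlike \cite{Hei,Mil}, we do not try to classify stable critical sets. We split them according to the sign of the average of $\langle x,N\rangle$ on the boundary, where $N$ is the exterior normal. When the average is positive, the set is convex. The volume outside it then satisfies a sharp inequality, which is a first order differential inequality for the isoperimetric profile. When the average is negative, the profile is concave enough to preserve this inequality as $c$ increases.

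It remains to check the inequality at one starting point. At $c=1/2$ this seems difficult, since the profile has a corner there. Instead we minimize within a connected component of a sublevel set of $P$. This continues the profile past the corner, and the min-max theorem shows that the continuation climbs as high as the area of the self-shrinking sphere.

Several ingredients are adapted from earlier work. The operator $L$ and the use of the mean curvature as a test function come from \cite{CM,Hei}, and their use on singular self-shrinkers from \cite{Zhu}. The passage from mean convexity to convexity is close to \cite{Lee,Hei2}. Differential inequalities for isoperimetric profiles go back to \cite{BP}, and the tail inequality is in the spirit of the Heintze--Karcher inequality. Min-max theory in Gaussian space appears in \cite{KZ}. We use the Allen--Cahn approach of \cite{Gua}, with an interpolation in the style of Almgren and Pitts (see also \cite{Dey}).

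\section{Preliminaries}\label{sec:pre}

Let $\X$ be the space of symmetric sets with $P<\infty$, with the metric $\gamma(\Omega\triangle\Omega')$. The function $P$ is lower semicontinuous, and the sets $\X_{b}:=\{\Omega\in\X\colon P(\Omega)\leq b\}$ are compact. In particular Problem \ref{prob} has a minimizer.

\subsection{Cylinders}

For real $k\geq1$, let $f_{k}$ be the probability density on $(0,\infty)$ proportional to $r^{k-1}e^{-r^{2}/2}$. Set $J_{k}(c):=f_{k}(r)$, where $\int_{0}^{r}f_{k}=c$. For integer $k$ this agrees with the earlier definition. With $\ell:=r-(k-1)/r$,
\begin{equation}\label{Jode}
J_{k}'=-\ell,\qquad -J_{k}J_{k}''=1+\frac{k-1}{r^{2}}=2-\frac{\ell}{r}.
\end{equation}
For $r>0$ and $0\leq\ell\leq r$, define
$$R(\ell,r):=\int_{0}^{\infty}\exp\Big(-\int_{0}^{t}\Big(\ell+s+\frac{(r-\ell)s}{r+s}\Big)ds\Big)dt.$$
Both partial derivatives of $R$ are negative. The inner integrand is $-(\log f_{k})'(r+s)$, so
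\begin{equation}\label{JR}
\frac{1-c}{J_{k}(c)}=R(\ell,r)\qquad\text{whenever }\ell\geq0.
\end{equation}

\begin{lemma}\label{lem:skew}
If $c\geq1/2$, then $J_{k}'(c)<0$ and $J_{k}(c)\leq J_{k}(1-c)$.
\end{lemma}
\begin{proof}
This is clear for $k=1$, so let $k>1$. We have $\ell\,d\ell=-(1+(k-1)/r^{2})\,d\log f_{k}$. Hence, at two points on opposite sides of the mode where $f_{k}$ takes the same value, $|\ell|$ is larger at the left point. Since $|dc|=|df_{k}|/|\ell|$, the tail to the left of the left point is lighter than the tail to the right of the right point. Both claims follow.
\end{proof}

\subsection{Local minimizers}

From now on $n\geq2$. We call $\Omega\in\X$ a \textbf{local minimizer} if $0<\gamma(\Omega)<1$ and $\Omega$ minimizes $P$ among the sets of the same volume in some neighborhood of $\Omega$ in $\X$.

The following facts are standard; see \cite{Mag} and \cite[Sections 2--3]{Hei}. A modification of $\Omega$ in a small ball away from the origin can be mirrored, and the volume can be restored elsewhere. So $\Omega$ almost minimizes perimeter away from the origin. Its boundary consists of a smooth hypersurface $\Sigma$, a singular set of dimension at most $n-7$, and possibly the origin. Comparison with $\Omega\setminus(B(x,r)\cup B(-x,r))$ shows that $\Sigma\cap B(x,r)$ has area $O(r^{n})$, locally uniformly in $x\in\R^{n+1}$. Hence $\ov{\Sigma}\setminus\Sigma$ has zero capacity. That is, there are even Lipschitz functions $\eta_{j}\colon\Sigma\to[0,1]$ with compact support such that
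\begin{equation}\label{cutoff}
\eta_{j}\to1,\qquad\int_{\Sigma}(1+\norm{x}^{2})\norm{\nabla\eta_{j}}^{2}\gamma\to0.
\end{equation}

Let $N$ be the exterior unit normal, $A:=\nabla N$, $H:=\mathrm{Tr}\,A$ and $h:=\langle x,N\rangle$. (Our $A$ is positive on spheres, opposite to \cite{Hei}.) By the first variation formula there is a constant $\ell\in\R$, the \textbf{multiplier} of $\Omega$, with
$$H=h-\ell\quad\text{on }\Sigma.$$
Put $\mathcal{L}:=\Delta-\langle x,\nabla\rangle$ and $L:=\mathcal{L}+\norm{A}^{2}+1$. From \cite[Sections 4 and 9]{Hei},
\begin{equation}\label{ids}
Lh=2h-\ell,\qquad LA=2A-\ell A^{2},\qquad\mathcal{L}\norm{x}^{2}=2(n-\norm{x}^{2}+\ell h).
\end{equation}
Let $\ov{f}$ be the average of $f$ over $\Sigma$ with weight $\gamma$. Define
$$Q(f,g):=\ov{\langle\nabla f,\nabla g\rangle-(\norm{A}^{2}+1)fg},\qquad Q(f):=Q(f,f).$$
Let $\mathcal{H}$ be the closure in $H^{1}(\Sigma,\gamma)$ of the even functions in $C_{c}^{\infty}(\Sigma)$.

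\begin{lemma}[\textbf{Second Variation}]\label{lem:var}
Let $\Omega$ be a local minimizer of volume $c$.
\begin{itemize}
\item[(a)] $Q$ is continuous on $\mathcal{H}$, and $Q(f)\geq0$ if $f\in\mathcal{H}$ and $\ov{f}=0$.
\item[(b)] $1,h\in\mathcal{H}$, and $Q(h,f)=-\ov{(2h-\ell)f}$ for all $f\in\mathcal{H}$. Also $\ov{\norm{x}^{2}}=n+\ell\ov{h}$. If $\ell\neq0$, then $\ov{h}\neq0$.
\item[(c)] Let $f\in\mathcal{H}$ with $\ov{f}\neq0$, and let $\epsilon>0$. There is a continuous family $\Omega_{u}\in\X$, defined for $u$ near $c$, with $\Omega_{c}=\Omega$ and $\gamma(\Omega_{u})=u$, such that $p(u):=P(\Omega_{u})$ is smooth and
$$p'(c)=-\ell,\qquad p(c)p''(c)\leq Q(f)/\ov{f}^{\,2}+\epsilon.$$
\end{itemize}
\end{lemma}
\begin{proof}
For even $f\in C_{c}^{\infty}(\Sigma)$, the second derivative of $P+\ell\gamma$ along a symmetric flow with normal speed $f$ is $P(\Omega)Q(f)$. This gives (a) and (c) for such $f$.

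Fix an even $\phi\in C_{c}^{\infty}(\Sigma)$ with $\ov{\phi}=1$. From $Q(f-\ov{f}\phi)\geq0$ we get $Q(f)\geq-C\ov{f^{2}}$, so
\begin{equation}\label{hardy}
\ov{\norm{A}^{2}f^{2}}\leq\ov{\norm{\nabla f}^{2}}+C\ov{f^{2}}.
\end{equation}
Thus $Q$ is continuous, and (a) and (c) extend to $\mathcal{H}$ by density.

Testing the last identity in \eqref{ids} against $\eta_{j}^{2}$ shows that $\norm{x}\in L^{2}(\Sigma,\gamma)$ and $\ov{\norm{x}^{2}}=n+\ell\ov{h}$. Taking $f=\eta_{j}(1+\norm{x}^{2})^{1/2}$ in \eqref{hardy} gives $(1+\norm{x})\norm{A}\in L^{2}(\Sigma,\gamma)$. Since $\norm{\nabla h}\leq\norm{A}\norm{x}$, we get $1,h\in\mathcal{H}$. The formula for $Q(h,f)$ follows from \eqref{ids}. If $\ov{h}=0$, then $0\leq Q(h)=-2\ov{h^{2}}$. So $h=0$, and $\ell=0$ by \eqref{ids}.
\end{proof}

We call a family as in (c) a \textbf{comparison family}. We use two choices of $f$. Writing $\mathrm{Var}\,h:=\ov{h^{2}}-\ov{h}^{2}$,
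\begin{equation}\label{two}
Q(1)\leq-1,\qquad\frac{Q(h)}{\ov{h}^{2}}=-\Big(2-\frac{\ell}{\ov{h}}+\frac{2\,\mathrm{Var}\,h}{\ov{h}^{2}}\Big).
\end{equation}

\section{Convexity and a Tail Inequality}\label{sec:convex}

For $\ell\geq0$, let $r_{n}(\ell)$ be the positive root of $r^{2}-\ell r=n$. This is the radius of the ball in $\R^{n+1}$ with multiplier $\ell$. Put $R_{n}(\ell):=R(\ell,r_{n}(\ell))$, so that $R_{n}'<0$.

\begin{theorem}[\textbf{Convexity and Tail Inequality}]\label{thm:convex}
Let $\Omega$ be a local minimizer with $\ell>0$ and $\ov{h}>0$. Then $\Omega$ is smooth and convex, $\ell\leq\ov{h}\leq r_{n}(\ell)$, and
\begin{equation}\label{tail}
\frac{1-\gamma(\Omega)}{P(\Omega)}\geq R(\ell,\ov{h})\geq R_{n}(\ell).
\end{equation}
\end{theorem}
\begin{proof}
\emph{Step 1: bounds on $\ov{h}$.} By Lemma \ref{lem:var},
$$0\leq Q(h-\ov{h})=-2\,\mathrm{Var}\,h-\ell\ov{h}+\ov{h}^{2}\big(1-\ov{\norm{A}^{2}}\big).$$
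Therefore
\begin{equation}\label{Abound}
\ov{\norm{A}^{2}}\leq1-\ell/\ov{h}=\ov{H}/\ov{h},
\end{equation}
and $\ov{h}\geq\ell$. Also $\ov{h}^{2}\leq\ov{\norm{x}^{2}}=n+\ell\ov{h}$, so $\ov{h}\leq r_{n}(\ell)$.

\emph{Step 2: $h\geq\ell$.} The positive and negative parts of $h$ lie in $\mathcal{H}$ and are $Q$-orthogonal. We have
$$Q(h_{+})=-2\ov{h_{+}^{2}}+\ell\,\ov{h_{+}},\qquad Q(h_{-})=-2\ov{h_{-}^{2}}-\ell\,\ov{h_{-}}.$$
The first is negative because $\ov{h_{+}}\geq\ell$. If $h_{-}\neq0$, the second is negative too, and a combination of $h_{+}$ and $h_{-}$ contradicts Lemma \ref{lem:var}(a). So $h\geq0$. At a zero of $h$ we would have $0\leq Lh=-\ell$, so $h>0$.

For compactly supported Lipschitz $f$, the identity $Lh=2h-\ell$ now gives
\begin{equation}\label{ground}
Q(f)+2\ov{f^{2}}=\ov{h^{2}\norm{\nabla(f/h)}^{2}}+\ell\,\ov{f^{2}/h}\geq\ell\,\ov{f^{2}/h}.
\end{equation}
By Fatou's lemma the inequality extends to $\mathcal{H}$. Since $Q(H,f)=-\ov{(2H-\ell\norm{A}^{2})f}$, we have $Q(H_{-})+2\ov{H_{-}^{2}}\leq0$. So $H_{-}=0$, that is, $h\geq\ell$.

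\emph{Step 3: smoothness and convexity.} By Step 2, $0\notin\ov{\Sigma}$, and $\langle x_{0},N\rangle\geq\ell/2$ near each $x_{0}\in\ov{\Sigma}$. So $\partial\Omega$ is locally a Lipschitz graph \cite[Theorem 4.8]{Giu}, and it is smooth by elliptic regularity.

Let $\kappa_{1}\leq\cdots\leq\kappa_{n}$ be the eigenvalues of $A$, and let $u:=\max(-\kappa_{1},0)$. By \eqref{ids} and $\ell>0$, we have $Lu\geq2u$ in the barrier sense, hence weakly. So $Q(\eta u)+2\ov{\eta^{2}u^{2}}\leq\ov{u^{2}\norm{\nabla\eta}^{2}}$ for compactly supported $\eta$. Combining this with \eqref{ground},
$$\ell\,\ov{\eta^{2}u^{2}/h}\leq\ov{\norm{A}^{2}\norm{\nabla\eta}^{2}}.$$
Taking $\eta$ to be a cutoff at infinity gives $u=0$, so $\ov{\Omega}$ is locally convex. Since $h>0$, it is star-shaped and hence connected. A connected, locally convex closed set is convex.

\emph{Step 4: the tail inequality.} The map $(x,t)\mapsto x+tN(x)$ is a bijection from $\Sigma\times(0,\infty)$ onto the exterior of $\Omega$, with Jacobian $\prod_{i}(1+t\kappa_{i})$. Using $\sum_{i}\kappa_{i}=h-\ell$,
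$$\frac{\gamma(x+tN)}{\gamma(x)}\prod_{i}(1+t\kappa_{i})=\exp\Big(-\int_{0}^{t}\Big(\ell+s+\sum_{i}\frac{s\kappa_{i}^{2}}{1+s\kappa_{i}}\Big)ds\Big).$$
Average over $\Sigma$ and apply Jensen's inequality to the exponential. The first inequality in \eqref{tail} then follows from
$$\ov{\sum_{i}\kappa_{i}\,\frac{s\kappa_{i}}{1+s\kappa_{i}}}\leq\frac{\ov{H}s}{\ov{h}+s}.$$
This is trivial if $\ov{H}=0$. Otherwise, apply Jensen's inequality to the increasing concave function $\kappa\mapsto s\kappa/(1+s\kappa)$, with weights $\kappa_{i}/\ov{H}$. The weighted mean of the $\kappa_{i}$ is $\ov{\norm{A}^{2}}/\ov{H}$, which is at most $1/\ov{h}$ by \eqref{Abound}. The second inequality in \eqref{tail} follows from $\ov{h}\leq r_{n}(\ell)$.
\end{proof}

\begin{lemma}[\textbf{Rigidity}]\label{lem:rigid}
Let $\Omega$ be a local minimizer of volume $c\geq1/2$ with $P(\Omega)=J_{k}(c)$, where $k$ is an integer. Suppose every comparison family satisfies $p\geq J_{k}$ near $c$. Then $\Omega$ is a rotation of $B^{k}\times\R^{n+1-k}$.
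\end{lemma}
\begin{proof}
Let $r$ be the radius of the $k$-cylinder of volume $c$. Comparing first derivatives, $\ell=-J_{k}'(c)>0$. Comparing second derivatives and using \eqref{Jode} and \eqref{two},
$$\frac{\ell}{r}+\frac{2\,\mathrm{Var}\,h}{\ov{h}^{2}}\leq\frac{\ell}{\ov{h}}.$$
So $\ov{h}>0$ and Theorem \ref{thm:convex} applies. By \eqref{JR} and \eqref{tail}, $R(\ell,r)\geq R(\ell,\ov{h})$, so $\ov{h}\geq r$. The displayed inequality then forces $h\equiv r$.

A symmetric convex set is the product of a subspace and a compact convex set. Here the compact factor has support function $r$, so it is a ball. Its dimension is $k$ because $H=r-\ell=(k-1)/r$.
\end{proof}

\section{Symmetric Sweepouts}\label{sec:width}

Let $W:=\max J_{n+1}$, the Gaussian surface area of the sphere of radius $\sqrt{n}$. A \textbf{$d$-chain} is a finite sequence in $\X$ whose consecutive terms are at distance less than $d$. The next theorem says that centered balls form an optimal symmetric sweepout.

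\begin{theorem}[\textbf{Symmetric Width}]\label{thm:width}
For every $b<W$ there is $d>0$ such that no $d$-chain in $\X_{b}$ joins $\emptyset$ to $\R^{n+1}$.
\end{theorem}

Let $\Psi$ be a smooth even function with $\Psi(t)=(1-t^{2})^{2}/4$ on $[-2,2]$, with $\Psi'>0$ on $(1,\infty)$, and with $\Psi''$ a positive constant near infinity. Put $\Phi(t):=\int_{0}^{t}\sqrt{2\Psi}$. On the even functions in $H^{1}(\R^{n+1},\gamma)$, define
$$E_{\epsilon}(u):=\int e_{\epsilon}(u)\,d\gamma,\qquad e_{\epsilon}(u):=\frac{1}{2\Phi(1)}\Big(\frac{\epsilon}{2}\norm{\nabla u}^{2}+\frac{\Psi(u)}{\epsilon}\Big).$$
Let $m_{\epsilon}$ be the infimum of $\max E_{\epsilon}$ over continuous paths of even functions from $-1$ to $1$. Theorem \ref{thm:width} follows from the next two lemmas, with $\delta<(W-b)/3$.

\begin{lemma}[\textbf{From Chains to Paths}]\label{lem:chain}
For every $\delta>0$ there is $d>0$ with the following property. If a $d$-chain in $\X_{b}$ joins $\emptyset$ to $\R^{n+1}$, then $\limsup_{\epsilon\to0}m_{\epsilon}\leq b+3\delta$.
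\end{lemma}
\begin{proof}
Choose $T$ so that centered balls of radius at least $T-1$ have $P<\delta$. Choose $s>0$ so that all balls of radius at most $4s\sqrt{n+1}$ have $P<\delta/2$. Let $d:=\delta s/(4n+4)$. By approximation we may replace the chain by a $2d$-chain in $\X_{b+\delta}$ of symmetric polyhedral sets with bounded boundary.

Let $\Omega,\Omega'$ be consecutive terms. Fix an integer $K\geq(T+1)/s$, and for $t\in(0,1)$ consider the hyperplanes $x_{i}=\pm(j+t)s$, $0\leq j\leq K$. By Fubini's theorem we can choose $t$ so that they meet $\Omega\triangle\Omega'$ in Gaussian area less than $\delta$ and contain no face of $\Omega$ or $\Omega'$. They divide $\R^{n+1}$ into symmetric pieces $U$. One piece is the exterior of a cube, and each of the others is a box with sides at most $2s$ together with its reflection.

Order the pieces by increasing value of $P(\Omega';U)-P(\Omega;U)$. In this order, replace $\Omega$ by $\Omega'$ on one piece at a time. Every intermediate set has $P\leq\max(P(\Omega),P(\Omega'))+\delta$. We obtain finitely many polyhedral sets in $\X_{b+2\delta}$, leading from $\emptyset$ to $\R^{n+1}$, such that consecutive sets $G,G'$ agree outside a single piece $U$.

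Let $q_{\epsilon}$ be the one-dimensional optimal profile, truncated so that $q_{\epsilon}(t)=\pm1$ for $\pm t\geq\sqrt{\epsilon}$. Let $u_{G}$ be $q_{\epsilon}$ composed with the signed distance to $\partial G$, taken positive in $G$. Then $E_{\epsilon}(u_{G})\to P(G)$, and $u_{G}=u_{G'}$ outside the $\sqrt{\epsilon}$-neighborhood of $U$.

There is a path of even functions $w_{\tau}$, $0\leq\tau\leq1$, with $|w_{\tau}|\leq1$, $w_{0}=1$, $w_{1}=-1$ on this neighborhood, and $E_{\epsilon}(w_{\tau})\leq\delta+o(1)$. If $U$ is a pair of boxes with centers $\pm x_{0}$, use $q_{\epsilon}(\mathrm{dist}(x,\{\pm x_{0}\})-\rho)$ with $\rho$ increasing from $-\sqrt{\epsilon}$ to $2s\sqrt{n+1}$. If $U$ is the outer piece, use $q_{\epsilon}(\rho-\norm{x})$ with $\rho$ decreasing from $\infty$ to $T$. The energy bound follows from the coarea formula.

The paths $\min(u_{G},w_{\tau})$ and $\min(u_{G'},w_{\tau})$ end at the same function, and $E_{\epsilon}(\min(u,w))\leq E_{\epsilon}(u)+E_{\epsilon}(w)$. Concatenating these paths proves the lemma.
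\end{proof}

We need the following local results on Allen--Cahn solutions \cite{HT,Ton,TW,Wic}. Their Riemannian versions are in \cite[Section 3 and Appendix B]{Gua}. Consider solutions with $|u_{\epsilon}|\leq1$ and locally bounded energy, as $\epsilon\to0$.
\begin{itemize}
\item[(i)] Along a subsequence, $u_{\epsilon}\to1_{\Omega}-1_{\Omega^{c}}$ for some set $\Omega$, and the energy measures converge to the weight of a stationary integral varifold. Its multiplicity is almost everywhere odd on $\partial^{*}\Omega$ and even elsewhere.
\item[(ii)] In an open set where infinitely many $u_{\epsilon}$ are stable, the support is a stable embedded minimal hypersurface, smooth outside a set of codimension at least $7$ in it.
\item[(iii)] If the conclusion of (ii) holds in a punctured ball, then it holds in the whole ball \cite{SS,Wic}.
\end{itemize}
These results apply to the Gaussian weight. For (i) and (ii), regard $u_{\epsilon}$ as a function on $\R^{n+1}\times S^{1}$ with the metric $dx^{2}+\gamma(x)^{2}d\theta^{2}$. For (iii), use the metric $\gamma^{2/n}dx^{2}$ on $\R^{n+1}$.

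\begin{lemma}[\textbf{The Min-Max Value}]\label{lem:minmax}
$\liminf_{\epsilon\to0}m_{\epsilon}\geq W$.
\end{lemma}
\begin{proof}
Suppose instead that $m_{\epsilon}\to m<W$ along a sequence.

\emph{Step 1: a limit surface.} Every path contains a function $u$ with $\int\Phi(u)\,d\gamma=0$. For such $u$, the $L^{1}$ Poincar\'e inequality gives $\int(|\Phi(u)|+\Psi(u))\,d\gamma\leq CE_{\epsilon}(u)$. Since $|\Phi|+\Psi$ is bounded away from zero, $m>0$.

The embedding $H^{1}(\gamma)\subset L^{2}(\gamma)$ is compact, so $E_{\epsilon}$ is a $C^{2}$ functional satisfying the Palais--Smale condition. The mountain pass theorem \cite[Chapter 10]{Gho} gives an even critical point $u_{\epsilon}$ with energy $m_{\epsilon}$ and Morse index at most one among even functions. Testing the equation with $(\pm u_{\epsilon}-1)_{+}$ shows that $|u_{\epsilon}|\leq1$. Stationarity under cutoffs of the vector field $x$ gives $\int\norm{x}^{2}e_{\epsilon}(u_{\epsilon})\,d\gamma\leq(n+1)m_{\epsilon}$, so no energy escapes to infinity. By (i), we get a symmetric set $\Omega$ and a self-shrinking varifold of Gaussian area $m$.

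A destabilizing function $f$ can be replaced by the even function $(f(x)^{2}+f(-x)^{2})^{1/2}$. So, of any two disjoint symmetric open sets, infinitely many $u_{\epsilon}$ are stable in at least one. Apply this to small annuli around $\pm x$. It shows that the conclusion of (ii) holds in a punctured ball around every $x\in\R^{n+1}$. By (iii), the regular part $\Sigma$ of the limit is stable near every point, and its singular set has dimension at most $n-7$. It satisfies $H=h$. Moreover,
\begin{equation}\label{twoset}
\Sigma\text{ is stable in at least one of any two disjoint symmetric open sets.}
\end{equation}

The Gaussian area of a self-shrinker equals its entropy, so each component of $\Sigma$ has area at least $(2\pi)^{-1/2}$, that of a hyperplane \cite[Lemma 7.10]{CM}, \cite{Zhu}. The numbers $\max J_{k+1}$ decrease with $k$ \cite{Sto}, so $m<W<\max J_{2}=e^{-1/2}<2(2\pi)^{-1/2}$. Hence $\Sigma$ is connected and has multiplicity one. By (i) it bounds the symmetric set $\Omega$. So $H$ is even, and $\Sigma$ is not a hyperplane.

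Local stability gives $\int_{\Sigma\cap B(x,r)}\norm{A}^{2}=O(r^{n-2})$, locally uniformly in $x$. The singular set has zero $(n-4)$-dimensional measure. So it admits cutoff functions $\eta$ for which both $\norm{\nabla\eta}^{2}$ and $\norm{A}^{2}\norm{\nabla\eta}^{2}$ have small integral on any given bounded set. We use these below, together with cutoffs at infinity.

\emph{Step 2: the case $H\not\equiv0$.} Since $LH=2H$, we have $Q(\eta H_{\pm})=-2\ov{\eta^{2}H_{\pm}^{2}}+\ov{H_{\pm}^{2}\norm{\nabla\eta}^{2}}$. By \eqref{twoset}, $H$ does not change sign. By the maximum principle we may assume $H>0$. Then
$$Q(f)+2\ov{f^{2}}=\ov{H^{2}\norm{\nabla(f/H)}^{2}}$$
for compactly supported $f$. In particular $\norm{A}\in L^{2}(\Sigma,\gamma)$. Take $f=\eta\norm{A}$. Simons' inequality $L\norm{A}\geq2\norm{A}$ \cite[Section 10]{CM} bounds the left side by $\ov{\norm{A}^{2}\norm{\nabla\eta}^{2}}$, which tends to $0$.

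So $\norm{A}/H$ is constant, and $A$ is locally bounded. Curvature is unbounded near a singular point of a stable hypersurface \cite{SS}, so there are no singular points. By \cite[Theorem 0.17]{CM}, $\Sigma=\sqrt{k}S^{k}\times\R^{n-k}$ up to rotation, with $1\leq k\leq n$. Then $m=\max J_{k+1}\geq W$, a contradiction.

\emph{Step 3: the case $H\equiv0$.} Now $\Sigma$ is a minimal cone other than a hyperplane. So the origin is singular and $n\geq7$. Simons' inequality for cones \cite{Sim}, \cite[Chapter 10]{Giu} gives $L\norm{A}\geq(2+2\norm{x}^{-2})\norm{A}$. Hence
$$Q(\norm{A}\phi)\leq\ov{\norm{A}^{2}\big(\norm{\nabla\phi}^{2}-(2+2\norm{x}^{-2})\phi^{2}\big)}.$$
The radial marginal of $\norm{A}^{2}\gamma$ on $\Sigma$ is proportional to $r^{n-3}e^{-r^{2}/2}$. For this weight, each of the two functions $\phi=(r^{2}-n+2)_{\pm}$ satisfies $\int(\phi')^{2}=2\int\phi^{2}$. After cutting off, we find that $\Sigma$ is unstable both in $\{\norm{x}^{2}<n-2\}$ and in $\{\norm{x}^{2}>n-2\}$. This contradicts \eqref{twoset}.
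\end{proof}

\section{Propagation}\label{sec:prop}

\begin{proof}[Proof of Theorem \ref{thm:prop}]
Write $J:=J_{n+1}$ and $\ell_{J}:=-J'$. Let $c_{W}$ be the point where $J$ attains its maximum $W$. By Lemma \ref{lem:skew}, $c_{W}<1/2$.

Let $\Omega$ minimize Problem \ref{prob} with volume $c\in[1/2,c_{0})$. By Lemma \ref{lem:var}(c) with $f=1$, the lower semicontinuous function $I_{n+1}$ is touched from above at every point by a smooth strictly concave function. So it is continuous and concave. It is also symmetric about $1/2$. Hence the multiplier of $\Omega$ is nonnegative if $c>1/2$. If $c=1/2$, we arrange this by passing to the complement if necessary.

\emph{Step 1: a restricted profile.} Fix $b$ with $J(1/2)<b<W$, and take $d$ from Theorem \ref{thm:width}. Let $\mathcal{C}$ consist of the sets joined to $\Omega$ by a $d$-chain in $\X_{b}$. It is open and closed in $\X_{b}$, hence compact. Define
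$$i(u):=\min\{P(\Omega')\colon\Omega'\in\mathcal{C},\ \gamma(\Omega')=u\},$$
with $i(u):=\infty$ if there is no such set. Then $i$ is lower semicontinuous and $i(c)=P(\Omega)<b$.

If $i(u)<b$, a set attaining $i(u)$ is a local minimizer, and its comparison families stay in $\mathcal{C}$ for volumes near $u$. So $\{i<b\}$ is open in $(0,1)$, and $i$ is continuous and strictly concave on each of its components. At an endpoint of a component that lies in $(0,1)$, lower semicontinuity forces $i\to b$.

Let $(\alpha,\beta)$ be the component containing $c$. Since the multiplier of $\Omega$ is nonnegative, $i$ decreases on $[c,\beta)$. So $\beta=1$, and therefore $\R^{n+1}\in\mathcal{C}$. By Theorem \ref{thm:width}, $\emptyset\notin\mathcal{C}$. Hence $\alpha>0$ and $i(\alpha+)=b$. By concavity, $i$ is strictly decreasing on $(\alpha,1)$.

Define $c_{b}\in(c_{W},1/2)$ by $J(c_{b})=b$. Centered balls of volume greater than $c_{b}$ are joined to $\R^{n+1}$ by a continuous path in $\X_{b}$. So they belong to $\mathcal{C}$, and
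\begin{equation}\label{ileJ}
\alpha\leq c_{b},\qquad i\leq J\text{ on }(c_{b},1),\qquad i(c_{0})=J(c_{0}).
\end{equation}
The last equality uses the hypothesis that the ball is optimal at volume $c_{0}$.

\emph{Step 2: a first order inequality.} On $(\alpha,1)$, let $\ell(u):=-i'(u+)$, a positive increasing function. Define
$$Z(u):=1-u-i(u)R_{n}(\ell(u)),\qquad\epsilon_{b}:=c_{b}-c_{W}.$$
We claim that
\begin{equation}\label{Z}
Z\geq-\epsilon_{b}\quad\text{on }(\alpha,1).
\end{equation}
By \eqref{JR}, $WR_{n}(0)=1-c_{W}$. So $Z(\alpha+)\geq1-c_{b}-WR_{n}(0)=-\epsilon_{b}$. The function $Z$ has locally bounded variation. Since $R_{n}$ decreases and $\ell$ increases, the singular part of $dZ$, including its jumps, is nonnegative. It therefore suffices to show that $Z'\geq0$ almost everywhere on $\{Z<0\}$.

Let $u$ be a point where $\ell$ is differentiable and $Z(u)<0$. A set attaining $i(u)$ has multiplier $\ell(u)>0$, and it violates \eqref{tail}. By Theorem \ref{thm:convex} and Lemma \ref{lem:var}(b), it has $\ov{h}<0$. Lemma \ref{lem:var}(c) and \eqref{two} then give $i\ell'\geq2$ at $u$. Thus
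$$Z'=-1+\ell R_{n}(\ell)-i\ell'R_{n}'(\ell)\geq-1+\ell R_{n}(\ell)-2R_{n}'(\ell).$$
Differentiating the identity $1-u=JR_{n}(\ell_{J})$ and using \eqref{Jode} shows that, for every $\ell>0$,
$$-1+\ell R_{n}(\ell)-\Big(2-\frac{\ell}{r_{n}(\ell)}\Big)R_{n}'(\ell)=0.$$
So $Z'\geq-\ell R_{n}'(\ell)/r_{n}(\ell)>0$, which proves \eqref{Z}.

\emph{Step 3: comparison with the ball.} Let $g:=J-i\geq0$ on $(c_{b},c_{0}]$. Below, $C$ denotes constants depending only on $n$ and $c_{0}$. Since $i\geq J(c_{0})$ on this interval, \eqref{Z} and \eqref{JR} give
$$R_{n}(\ell)-R_{n}(\ell_{J})\leq\frac{1-u+\epsilon_{b}}{i}-\frac{1-u}{J}\leq C(g+\epsilon_{b}).$$
The derivative $R_{n}'$ is negative and bounded away from zero on $[0,\ell_{J}(c_{0})]$. Hence $g'=\ell-\ell_{J}\geq-C(g+\epsilon_{b})$ almost everywhere. By \eqref{ileJ}, $g(c_{0})=0$. Gronwall's inequality, applied backward from $c_{0}$, gives
$$i\geq J-C\epsilon_{b}\quad\text{on }(c_{b},c_{0}].$$

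Now take any comparison family through $\Omega$. Restrict it to a small interval in $(c_{W},c_{0})$ around $c$, on which $\sup p<W$. For all $b$ close to $W$ the family lies in $\mathcal{C}$, so $p\geq J-C\epsilon_{b}$. Letting $b\to W$ gives $p\geq J$ near $c$. In particular $P(\Omega)=J(c)$, and $\Omega$ is the centered ball by Lemma \ref{lem:rigid}.
\end{proof}

\section{Comparing the Cylinders}\label{sec:order}

To apply Theorem \ref{thm:prop}, we need each $k$ to be the best choice for some volume. We prove this by differentiating in the real parameter $k$.

\begin{lemma}\label{lem:k}
There is a strictly decreasing function $c^{*}\colon[3,\infty)\to(1/2,1)$, with limit $1/2$ at infinity, such that $\partial_{k}J_{k}(c)$ has the sign of $c-c^{*}(k)$.
\end{lemma}
\begin{proof}
Put $a:=k/2$, $\beta:=a+1/2\geq2$, and $z=e^{x}:=r^{2}/2$, where $r$ is the $c$-quantile of $f_{k}$. Let $\psi:=\Gamma'/\Gamma$.

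\emph{Step 1: an integral formula.} Let $\sigma$ be the derivative of $x$ with respect to $a$ at fixed $c$, and let $G(x):=e^{x/2}\sigma$. Then $\partial_{a}r=G/\sqrt{2}$ and $1/J_{k}=\partial_{c}r$. So $\partial_{k}J_{k}$ has the sign of $-G'(x)$.

Since $z$ is a quantile of the Gamma distribution with parameter $a$,
$$z^{a}e^{-z}\sigma=\int_{0}^{z}(\psi(a)-\log t)\,t^{a-1}e^{-t}dt.$$
Thus $\sigma$ is the unique solution of
\begin{equation}\label{stein}
z\,\partial_{z}\sigma+(a-z)\sigma=\psi(a)-\log z
\end{equation}
with $z^{a}e^{-z}\sigma\to0$ as $z\to\infty$. It is given by
$$\sigma=\frac{1}{2\pi i}\int_{\mathrm{Re}\,p=1/2}\frac{\pi^{2}}{\sin^{2}\pi p}\,\frac{\Gamma(a)}{\Gamma(a+1-p)}\,z^{-p}\,dp.$$
Indeed, for this function the left side of \eqref{stein} is the difference of the integrals of $\frac{\pi^{2}}{\sin^{2}\pi p}\frac{\Gamma(a)}{\Gamma(a-p)}z^{-p}$ over the lines $\mathrm{Re}\,p=\pm1/2$, divided by $2\pi i$. This equals the residue at $p=0$, which is $\psi(a)-\log z$. Therefore
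\begin{equation}\label{G}
G(x)=\frac{\pi\Gamma(a)}{2}\int_{\R}\frac{e^{i\xi x}}{\cosh^{2}(\pi\xi)\,\Gamma(\beta+i\xi)}\,d\xi.
\end{equation}

\emph{Step 2: $G'$ has one zero.} The function $w:=G'$ is analytic, tends to $0$ at $\pm\infty$, and takes both signs. Differentiating \eqref{stein} twice gives
$$w''+(a-\tfrac32-z)w'-(a-\tfrac12+z)w=\tfrac14e^{x/2}(x-\psi(a)).$$
So a local maximum with $w>0$ lies in $\{x<\psi(a)\}$, and a local minimum in $\{x<\psi(a)\}$ has $w>0$. The same holds with all signs reversed. Hence $\{w>0\}$ and $\{w<0\}$ are intervals, and the first lies to the left of the second. So $w$ has a single zero $x^{*}$, and $G$ is maximal there. Let $c^{*}(k)$ be the corresponding volume. To show that $c^{*}$ decreases, it suffices to prove
\begin{equation}\label{goal}
G''<0\quad\text{and}\quad\partial_{a}G'+\sigma G''<0\quad\text{at }x^{*},
\end{equation}
since then $dx^{*}/da<\sigma$.

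\emph{Step 3: locating $x^{*}$.} Let $\zeta_{q}:=\sum_{j\geq0}(\beta+j)^{-q}$. Then $\zeta_{2}=\psi'(\beta)<0.645$ and $\zeta_{3}=-\psi''(\beta)/2<0.203$. We will use
\begin{equation}\label{trig}
\zeta_{2}^{2}\geq2\zeta_{3},\qquad e^{-\psi(\beta)}\geq\zeta_{2}.
\end{equation}
The first holds because $(\psi')^{2}+\psi''$ tends to $0$ at infinity, and its value at $\beta$ exceeds its value at $\beta+1$ by $2\beta^{-2}(\psi'(\beta)-\beta^{-1}-\beta^{-2}/2)>0$. It implies that $e^{\psi}\psi'$ increases to its limit $1$, which is the second.

Write $\Gamma(\beta)/\Gamma(\beta+i\xi)=Me^{-i\vartheta}$. By the product formula,
$$M^{2}=\prod_{j\geq0}\Big(1+\frac{\xi^{2}}{(\beta+j)^{2}}\Big),\qquad\vartheta=\xi\psi(\beta)+\sum_{j\geq0}\Big(\frac{\xi}{\beta+j}-\arctan\frac{\xi}{\beta+j}\Big).$$
Let $s:=x-\psi(\beta)$ and $\varphi:=\xi x-\vartheta$. Then $|\varphi-s\xi|\leq\zeta_{3}\xi^{3}/3$ for $\xi>0$. Let $\langle\cdot\rangle$ denote the average over $\xi>0$ with weight $\xi^{2}M\cosh^{-2}(\pi\xi)$. By \eqref{G}, there is $K=K(a)>0$ with
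$$G'=-K\langle\xi^{-1}\sin\varphi\rangle,\qquad G''=-K\langle\cos\varphi\rangle.$$

We have $\partial_{\xi}\log M\leq\sum_{j\geq0}\xi/((j+\frac12)^{2}+\xi^{2})=\frac{\pi}{2}\tanh\pi\xi$. Also $3y(1-\tanh y)\leq1$ for $y>0$. Together these show that the weight divided by $\xi^{5/2}e^{-3\pi\xi/2}$ is decreasing. So its moments are at most those of this Gamma density:
$$\langle\xi\rangle<0.75,\qquad\langle\xi^{2}\rangle<0.71,\qquad\langle\xi^{3}\rangle<0.83,\qquad\langle\xi^{4}\rangle<1.15.$$
For $s=\pm\zeta_{3}/4$ we get $|\langle\xi^{-1}\sin\varphi\rangle-s|\leq0.71(\zeta_{3}/3+|s|^{3}/6)<|s|$. Hence $|s|<\zeta_{3}/4$ at $x^{*}$. In particular $e^{x^{*}}=a+O(1)$, so $c^{*}(k)\to1/2$ by the central limit theorem. Moreover, at $x^{*}$ we have $|\varphi|\leq\zeta_{3}(\xi/4+\xi^{3}/3)$, so
\begin{equation}\label{phi}
\langle|\varphi|\rangle<0.1,\qquad\langle\xi|\varphi|\rangle<0.115,\qquad\langle\cos\varphi\rangle>0.9.
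\end{equation}
This gives the first part of \eqref{goal}.

\emph{Step 4: the second part of \eqref{goal}.} Average \eqref{G} over $x=\log Y$, where $Y$ has the Gamma distribution with parameter $\beta$. The result is $\Gamma(a)/\Gamma(\beta)$. Since $\psi'$ decreases, Taylor's formula gives
$$G(x^{*})\geq\Gamma(a)/\Gamma(\beta)\geq e^{-\psi(\beta)/2+\zeta_{2}/8}.$$
Using $\sigma=e^{-x^{*}/2}G(x^{*})$, $s<\zeta_{3}/4$ and \eqref{trig},
$$\sigma-\zeta_{2}\geq\zeta_{2}(\zeta_{2}-\zeta_{3})/8\geq(1/4-\zeta_{2}/8)\zeta_{3}>0.169\,\zeta_{3}.$$
From the series for $\vartheta$ and $M$,
$$0\leq\zeta_{2}-\xi^{-1}\partial_{a}\vartheta\leq\zeta_{3}\xi/2,\qquad|\partial_{a}\log M|\leq\zeta_{3}\xi^{2}.$$
Differentiate \eqref{G} in $a$ and use $G'(x^{*})=0$. With $-\cos\varphi\leq|\varphi|/2$ and \eqref{phi}, we obtain
\begin{align*}
K^{-1}(\partial_{a}G'+\sigma G'')
&=\big\langle(\xi^{-1}\partial_{a}\vartheta-\sigma)\cos\varphi-\xi^{-1}(\partial_{a}\log M)\sin\varphi\big\rangle\\
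&\leq-(\sigma-\zeta_{2})\langle\cos\varphi\rangle+\tfrac54\zeta_{3}\langle\xi|\varphi|\rangle\\
&<(-0.152+0.144)\,\zeta_{3}<0.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Suppose $J_{k}(c)=J_{k+1}(c)$ with $c\geq1/2$. Let $(\ell,r)$ and $(\ell',r')$ be the parameters of the two cylinders. By \eqref{JR}, $R(\ell,r)=R(\ell',r')$. If $\ell\leq\ell'$, then $r<r'$, which contradicts the monotonicity of $R$. So $\ell>\ell'$, and $J_{k+1}-J_{k}$ has positive derivative at $c$. Thus this difference has at most one zero $a_{k}$ in $[1/2,1)$, where it changes sign from negative to positive.

For $k\geq3$, Lemma \ref{lem:k} shows that the zero exists and that $c^{*}(k+1)<a_{k}<c^{*}(k)$. So $a_{3}>a_{4}>\cdots$, with limit $1/2$. Finally, direct evaluation gives the following values, rounded to four places.
$$\begin{array}{c|cccc}
c&J_{1}&J_{2}&J_{3}&J_{4}\\ \hline
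0.80&0.3510&0.3588&&\\
0.68&0.4866&0.4831&0.4847&\\
0.63&&0.5218&0.5209&0.5212
\end{array}$$
Hence $0.8>a_{1}>0.68>a_{2}>0.63>a_{3}$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

The following lemma is the only place where Theorem \ref{thm:viana} is used.

\begin{lemma}\label{lem:limit}
Theorem \ref{thm:viana} implies \eqref{DF}.
\end{lemma}
\begin{proof}
Give $\sqrt{M}S^{M}$ its normalized measure. Let $\Omega\subset\R^{n+1}$ be symmetric and polyhedral, with bounded boundary. The preimage of $\Omega$ under the projection of $\sqrt{M}S^{M}$ to the first $n+1$ coordinates is antipodally symmetric. Its volume and perimeter converge to $\gamma(\Omega)$ and $P(\Omega)$ as $M\to\infty$. By approximation and Theorem \ref{thm:viana}, there are tubes $\{x_{1}^{2}+\cdots+x_{k}^{2}\leq\rho^{2}\}\subset\sqrt{M}S^{M}$, with $M\to\infty$ and $k=k(M)$, whose volumes tend to $c$ and whose perimeters have limit superior at most $I_{n+1}(c)$.

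The perimeter of such a tube is the value, at its boundary, of the density of the distance $t$ to its core. This density is log-concave and proportional to
$$\sin^{k-1}(t/\sqrt{M})\cos^{M-k}(t/\sqrt{M}).$$
After passing to a subsequence, there are three cases. If $k$ is constant, the perimeters tend to $J_{k}(c)$. If $j=M+1-k$ is constant, they tend to $J_{j}(1-c)$, which is at least $J_{j}(c)$ by Lemma \ref{lem:skew}.

In the remaining case $k\to\infty$ and $M-k\to\infty$. The second derivative of the logarithm of the density then tends to $-2$ within any bounded distance of the mode. So the recentered densities converge uniformly to the Gaussian density of variance $1/2$. The same is true of $f_{j}$ as $j\to\infty$, so the perimeters tend to $\lim_{j\to\infty}J_{j}(c)$. In each case \eqref{DF} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $1\leq k\leq n+1$. By Theorem \ref{thm:order}, $J_{k}=\inf_{j}J_{j}$ on $[a_{k},a_{k-1}]$. The $k$-cylinder fits in $\R^{n+1}$, so \eqref{DF} gives $I_{n+1}=J_{k}$ on this interval. For $a_{k}<c<a_{k-1}$, every comparison family through a minimizer satisfies $p\geq J_{k}$ near $c$. By Lemma \ref{lem:rigid}, the minimizer is a rotation of the $k$-cylinder.

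In particular, the ball $B^{n+1}$ is optimal at volume $c_{0}=a_{n}>1/2$. Theorem \ref{thm:prop} then covers all $c\in[1/2,a_{n})$. Finally, $J_{n+1}(1/2)$ decreases in $n$ by Theorem \ref{thm:order}. Its limit is $1/\sqrt{\pi}$, the peak of the Gaussian density of variance $1/2$.
\end{proof}

\section{Open Questions}

\begin{itemize}
\item Are the two cylinders the only minimizers at the volumes $a_{k}$?
\item Is every convex local minimizer a round cylinder? Milman \cite{Mil} proved this in the plane. A proof in all dimensions could lead to a proof of \eqref{DF} that avoids projective spaces.
\end{itemize}

\end{document}
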